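\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Fourier restriction in arbitrary codimension]{Endpoint $L^2$ Fourier restriction for hyperbolic manifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Knapp's example is the only obstruction to $L^2$ Fourier extension estimates, endpoint included, for the graph of any bilinear map $\R^k\times\R^l\to\R^n$. From this we determine the $L^s_tL^r_x$ Strichartz estimates with $s\ge 2r$ for every quadratic manifold, of any dimension and codimension. In particular, a quadratic manifold satisfies a global Strichartz estimate exactly when it is well-curved.
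\end{abstract}

\maketitle

\section{Introduction}

Let $Q:\R^d\to\R^n$ be a map whose components are real quadratic forms. The extension operator for its graph, a submanifold of $\R^{d+n}$ of codimension $n$, is
\[
\cE_Qf(x,t)=\int_{\R^d}e\big(x\cdot\zeta+t\cdot Q(\zeta)\big)f(\zeta)\,d\zeta,\qquad e(a)=e^{2\pi ia}.
\]
We study the analogue of the Stein--Tomas theorem for $\cE_Q$. Here $f$ is supported in a \emph{domain} $\Omega$, by which we mean a closed, origin-symmetric convex set with nonempty interior, possibly unbounded.

Call a pair of bounded domains $A\subseteq\R^d$, $T\subseteq\R^n$ \emph{flat} if $|t\cdot Q(\zeta)|\le1$ for all $\zeta\in A$ and $t\in T$, and set
\[
K_\gamma(Q,\Omega)=\sup\{|A|^\gamma|T|:(A,T)\text{ is flat and }A\subseteq\Omega\}.
\]
By Knapp's example, $\cE_Q$ can map $L^2(\Omega)$ to $L^s_tL^r_x$ only if $K_\gamma(Q,\Omega)<\infty$, where
\begin{equation}\label{E:gamma}
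\gamma=s\left(\tfrac12-\tfrac1r\right).
\end{equation}
The basic open question in higher codimension is whether this condition is sufficient when $s=r$. We answer it for all bilinear maps. Their graphs are the counterparts, in arbitrary codimension, of the hyperbolic paraboloid.

\begin{theorem}\label{T:1}
Let $B:\R^k\times\R^l\to\R^n$ be bilinear, regarded as a quadratic map on $\R^{k+l}$. Let $\Omega=\Omega_1\times\Omega_2$ be a product of domains in $\R^k$ and $\R^l$. For $2<r\le s<\infty$,
\begin{equation}\label{E:T1}
\|\cE_B\|^s_{L^2(\Omega)\to L^s_tL^r_x}\sim K_\gamma(B,\Omega),
\end{equation}
with constants depending only on the dimensions and the exponents.

If $\Omega$ is bounded and the components of $B$ are linearly independent, then there is a rational number $\gamma_B>0$ with the following property. For $1<p\le2$ and $1\le q<\infty$, $\cE_B$ maps $L^p(\Omega)$ to $L^q$ if and only if $q\ge(1+\gamma_B)p'$.
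\end{theorem}

No curvature hypothesis is made in Theorem \ref{T:1}. The best exponent allowed by scaling is $q=2+\frac{4n}d$ when $p=2$, and the quantity which decides whether it is attained is
\[
\cA(Q)=\inf_{g\in SL_d(\R),\ h\in SL_n(\R)}\ \sup_{|\zeta|\le1}|hQ(g\zeta)|.
\]
Following Gressman \cite{G19}, we call $Q$ \emph{well-curved} if $\cA(Q)>0$. Our method also gives the endpoint estimate with affine measure, uniformly over a class of ruled polynomial manifolds.

\begin{theorem}\label{T:2}
Let $d=2k$. Let $\Gamma$ be an $n\times k$ matrix of polynomials on $\R^k$ of degree at most $m$, and let $\phi:\R^k\to\R^n$ be continuous. Put $B^\xi(u,\eta)=(u\cdot\nabla\Gamma)(\xi)\eta$, and equip
\[
\Sigma=\{(\xi,\eta,\Gamma(\xi)\eta+\phi(\xi)):\xi,\eta\in\R^k\}
\]
with the measure $d\sigma=\cA(B^\xi)^{\frac{nd}{d+2n}}\,d\xi\,d\eta$. Then
\begin{equation}\label{E:T2}
\|\widehat{f\,d\sigma}\|_{L^{2+4n/d}(\R^{d+n})}\le C_{d,n,m}\|f\|_{L^2(\sigma)}.
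\end{equation}
Any continuous weight $\omega(\xi)\ge 0$ for which $\omega\,d\xi\,d\eta$ obeys such an estimate is bounded by a constant multiple of the density of $\sigma$.

In particular, if a quadratic map $Q$ vanishes on a subspace of dimension $d/2$, then $\cE_Q:L^2(\R^d)\to L^{2+4n/d}$ if and only if $Q$ is well-curved.
\end{theorem}

Polarization produces a bilinear map from any quadratic one. This lets us drop every structural hypothesis, at the price of a smaller range of exponents.

\begin{theorem}\label{T:3}
Let $Q$ be any quadratic map and $\Omega$ any domain. For $4<2r\le s<\infty$,
\[
\|\cE_Q\|^s_{L^2(\Omega)\to L^s_tL^r_x}\sim K_\gamma(Q,\Omega).
\]
\end{theorem}

\begin{corollary}\label{C:4}
For any quadratic map $Q$, the following are equivalent.
\begin{itemize}
\item[(i)] $Q$ is well-curved.
\item[(ii)] $\cE_Q:L^2(\R^d)\to L^s_tL^r_x$ for some $2<r<\infty$ and $1\le s<\infty$.
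\item[(iii)] $\cE_Q:L^2(\R^d)\to L^s_tL^r_x$ whenever $\frac{2n}s+\frac dr=\frac d2$ and $2<r\le2+\frac{2n}d$.
\end{itemize}
Moreover, let $\Omega$ be bounded and suppose that Knapp's condition $K_{q_0/2-1}(Q,\Omega)<\infty$ holds for some $q_0>2$. Then $\cE_Q:L^2(\Omega)\to L^q$ for all $q\ge\min\{q_0+2,\ 2q_0-2\}$.
\end{corollary}

We do not prove the diagonal estimate at $q=q_0$ for a general quadratic map. Outside the classes in Theorems \ref{T:1} and \ref{T:2}, the gap in Corollary \ref{C:4} remains.

The proof has two steps. The first replaces the oscillatory operator by a positive generalized Radon transform, and dominates that transform by an average of expressions attached to single ellipsoids. The second bounds each of these expressions by the Knapp constant. It turns out to be controlled by the Jacobian of a rational map from the time variables into a Grassmannian, and B\'ezout's theorem bounds the integral of that Jacobian. Neither step sums over scales, which is why we reach the endpoint.

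For comparison, consider $B(\xi,\eta)=\xi\wedge\eta$ on $\R^k\times\R^k$, $k\ge2$. Theorem \ref{T:2} gives the sharp estimate $L^2\to L^{k+1}$ (see Remark \ref{R:examples}). When $k$ is odd, the Hessian of $t\cdot B$ is singular for \emph{every} $t$. Thus no condition on the determinant of that Hessian of the kind described below can be necessary once $n\ge3$.

\subsection{Background and motivation}

For $n=1$ the problem was solved by Tomas, Stein and Strichartz \cite{T75,S77}. Christ \cite{C82} and Mockenhaupt \cite{M96} obtained the exponent $2+\frac{4n}d$ in higher codimension by assuming that a negative power of $\det D^2(t\cdot Q)$ is integrable over the unit sphere in $t$. Such conditions are essentially sharp for $n=2$; see also \cite{DMV25}. Particular manifolds of large codimension have been treated using their special structure, for instance in \cite{C85,O05}. To our knowledge, the $L^2$ estimates had not been characterized for all bilinear maps in any codimension $n\ge 3$.

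Oberlin \cite{O03} studied the necessary condition obtained by testing on convex sets, and Gressman \cite{G19} related it to affine measure and to semistability in the sense of geometric invariant theory. Since that condition is necessary for the estimate and implies Knapp's condition, Theorem \ref{T:1} shows that it is sufficient for bilinear maps when $p\le2$. Sharp $\ell^p$ decoupling is known for every quadratic manifold \cite{GOZZ23}, but already for the hyperbolic paraboloid it does not yield the Stein--Tomas theorem \cite{GMO24}. For hypersurfaces with affine measure, see \cite{O12,CKZ13,L22}.

Our first step resembles an idea of Craig and Stovall \cite{CS26}. To reach the scaling line for hyperbolic surfaces in $\R^3$, they use Plancherel's theorem to convert $\cE f\,\overline{\cE g}$ into a positive generalized Radon transform, in the spirit of \cite{MVV99}. They then estimate it through Jacobians and bounds for the multiplicity of polynomial maps. This treats a multiparameter family of Knapp examples without any appeal to Fourier decay.

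We make a similar conversion with the Hausdorff--Young inequality in place of Plancherel's theorem, so that every exponent $r>2$ is available. Applied to $f\otimes\bar f$, this step is familiar from Lieb's work on ambiguity functions \cite{L90}. In place of the method of refinements we use Guth's polynomial visibility theorem \cite{Gu10} and an intersection estimate of the type introduced by Zhang \cite{Z18}; see also \cite{ZK20}. The use of these tools for Radon-like transforms is due to Gressman \cite{G21,G24}, who also characterized by a curvature condition the transforms which attain the best possible exponents \cite{G23}. The Radon estimate behind Theorem \ref{T:2} belongs to that theory. We give a direct proof which also covers bounded domains, degenerate maps and mixed norms, as Theorems \ref{T:1} and \ref{T:3} require.

\subsection{Outline of paper}
\begin{itemize}
\item In Section 2, we record the elementary properties of the Knapp constant. We then attach a flat pair to each ellipsoid and each time, and prove the integral bound for these pairs.
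\item In Section 3, we prove a factorization estimate for integrals over polynomial graphs.
\item In Section 4, we combine the two to prove Theorems \ref{T:1} and \ref{T:2}.
\item In Section 5, we deduce Theorem \ref{T:3} and Corollary \ref{C:4}.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item Implicit constants in $\lesssim$ and $\sim$ depend only on the dimensions, the exponents and the degree bound $m\ge1$, unless we say otherwise.
\item Ellipsoids are centered at the origin, $\B^j$ is the closed unit ball of $\R^j$, and $A^\circ$ is the polar of $A$. By John's theorem, every bounded domain is comparable to an ellipsoid. Hence $|A||A^\circ|\sim1$, and $|A|$ is comparable to the volume of any central section times the volume of the projection to the orthogonal complement.
\item We define the symmetric matrix $Q_t$ by $t\cdot Q(\zeta)=\frac12\langle Q_t\zeta,\zeta\rangle$. For bilinear $B$, we instead let $B_t:\R^k\to\R^l$ denote the map with $t\cdot B(\xi,\eta)=\langle B_t\xi,\eta\rangle$.
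\end{itemize}

\subsection*{AI Statement} This article was written by an AI system.

\section{Flat pairs}

\subsection{The Knapp constant}

Shrinking $A$ preserves flatness. Therefore $K_\gamma(Q,C\Omega)\sim K_\gamma(Q,\Omega)$ for any constant $C$, and restricting to ellipsoids $A,T$ changes $K_\gamma$ by a bounded factor. For bilinear $B$ and $\Omega=\Omega_1\times\Omega_2$, we write $K^\times_\gamma(B,\Omega)$ for the supremum restricted to product sets $A=A_1\times A_2$. Thus $K^\times_\gamma\le K_\gamma$.

\begin{lemma}\label{L:knapp}
Let $Q$ be a quadratic map.
\begin{itemize}
\item[(a)] For $1\le p,r,s<\infty$ and $\gamma=s(\frac1{p'}-\frac1r)$, we have
$K_\gamma(Q,\Omega)\lesssim\|\cE_Q\|^s_{L^p(\Omega)\to L^s_tL^r_x}$.
\item[(b)] $K_{2n/d}(Q,\R^d)\sim\cA(Q)^{-n}$, and $K_\gamma(Q,\R^d)=\infty$ for $\gamma\ne2n/d$.
\item[(c)] If the components of $Q$ are linearly independent, there is a rational number $\gamma_Q\ge2n/d$ such that, for bounded $\Omega$, $K_\gamma(Q,\Omega)<\infty$ if and only if $\gamma\ge\gamma_Q$.
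\end{itemize}
\end{lemma}

\begin{proof}
(a) If $(A,T)$ is flat and $f=1_{A/100}$, then $|\cE_Qf|\gtrsim|A|$ on $A^\circ\times T$. Now use $|A^\circ|\sim|A|^{-1}$.

(b) Write two ellipsoids as $A=ag\B^d$ and $T=bh^T\B^n$, where $a,b>0$ and $g,h$ have determinant one. They are flat exactly when $a^2b\sup_{|\zeta|\le1}|hQ(g\zeta)|\le1$, while $|A|^{2n/d}|T|\sim(a^2b)^n$. The second claim follows on replacing $(A,T)$ by $(\lambda A,\lambda^{-2}T)$.

(c) We may take $\Omega=\B^d$. Let $\tau(a)$ be the supremum of $|T|$ over flat pairs of ellipsoids with $A\subseteq\B^d$ and $|A|\ge a$. Such an $A$ contains a ball of radius $\gtrsim a$, so $\|Q_t\|\lesssim a^{-2}$ on $T$, and $\tau(a)$ is finite. By the Tarski--Seidenberg theorem, $\tau$ is a semialgebraic function. Hence $\tau(a)$ is asymptotic to a positive multiple of $a^{-\gamma_Q}$ as $a\to0$, for some rational $\gamma_Q$. Taking $A$ and $T$ to be balls shows that $\gamma_Q\ge2n/d$, and the claim follows.
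\end{proof}

\begin{remark}\label{R:examples}
Let $Q_1,\dots,Q_n$ be the Hessians of the components of $Q\neq 0$. Suppose that $\sum_jQ_j^2$ and $(\operatorname{tr}Q_iQ_j)_{i,j}$ are both scalar matrices. Then $Q$ is well-curved, by the Kempf--Ness argument. Indeed, the hypothesis is invariant under orthogonal changes of basis. So we may suppose that $g$ and $h$ are diagonal, with entries $e^{x_a}$ and $e^{y_j}$, where $\sum x_a=\sum y_j=0$. Jensen's inequality then gives
\[
\sum_{a,b,j}(Q_j)_{ab}^2\,e^{2(x_a+x_b+y_j)}\ge\sum_{a,b,j}(Q_j)_{ab}^2 .
\]
The hypothesis holds for $\xi\wedge\eta$, where $2+\frac{4n}d=k+1$. It also holds for the multiplication of square matrices, where $2+\frac{4n}d=4$.
\end{remark}

\subsection{Flat pairs associated to an ellipsoid}

Let $E\subseteq\R^k\times\R^l$ be an ellipsoid and $M:\R^k\to\R^l$ a linear map. Write $\pi_M(\xi,y)=y-M\xi$, and define
\begin{gather*}
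A_1(E,M)=\{\xi:(\xi,M\xi)\in E\},\qquad A_2(E,M)=(\pi_ME+\B^l)^\circ,\\
\rho(E,M)=|A_1(E,M)|\,|A_2(E,M)|.
\end{gather*}
Note that $A_2(E,M)\subseteq\B^l$. The shear $(\xi,y)\mapsto(\xi,y-M\xi)$ preserves volume, so
\begin{equation}\label{E:volume}
|E|\sim|A_1(E,M)|\,|\pi_ME|\lesssim\frac{|A_1(E,M)|}{|A_2(E,M)|}.
\end{equation}
The next lemma turns the supremum in Knapp's condition into an integral over all times.

\begin{lemma}\label{L:grassmann}
Let $B$ be bilinear, let $\gamma>0$, and let $E\subseteq C\B^k\times\R^l$ be an ellipsoid, where $C\lesssim1$. Then
\[
\int_{\R^n}\rho(E,B_t)^\gamma\,dt\lesssim K^\times_\gamma(B,\B^k\times\B^l).
\]
\end{lemma}

\begin{proof}
Assume that the right side, which we call $K$, is finite. Give $\R^{k+l}$ the inner product whose unit ball is $E$, and use an orthonormal basis for it to write matrices. Let $V(t)\xi=(\xi,B_t\xi)$, and let
\[
P(t)=V(t)\big(V(t)^TV(t)\big)^{-1}V(t)^T
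\]
be the orthogonal projection onto the graph of $B_t$. The entries of $P(t)$ lie in $[-1,1]$. They are quotients of polynomials of degree at most $2k$, with the common denominator $\det V^TV>0$.

We regard $P$ as a map from $\R^n$ into the matrices with the Hilbert--Schmidt norm, and let $J(t)$ be its $n$-dimensional Jacobian. By the Cauchy--Binet formula, $J$ is at most the sum of the absolute Jacobians of the maps $\R^n\to[-1,1]^n$ formed from $n$ entries of $P$. By B\'ezout's theorem, a point has at most $(2k)^n$ nondegenerate preimages under any one of these. The area formula therefore gives
\begin{equation}\label{E:J}
\int_{\R^n}J(t)\,dt\lesssim1.
\end{equation}

Now fix $t$, write $A_i=A_i(E,B_t)$, and set $T=\{\tau\in\R^n:\|\partial_\tau P(t)\|_{HS}\le1\}$. Differentiating $PV\xi=V\xi$ in the direction $\tau$, we find
\[
(\partial_\tau P)V\xi=(I-P)(0,B_\tau\xi).
\]
If $\tau\in T$ and $\xi\in A_1$, then $V\xi\in E$, so the left side lies in $E$. Apply $\pi_{B_t}$, which annihilates the range of $P$. We obtain $B_\tau\xi\in\pi_{B_t}E$, and hence
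\[
|\tau\cdot B(\xi,\eta)|\le1\qquad\text{for all }\tau\in T,\ \xi\in A_1,\ \eta\in A_2 .
\]
Since $A_1\subseteq C\B^k$ and $A_2\subseteq\B^l$, it follows that $\rho(E,B_t)^\gamma|T|\lesssim K$. In particular $T$ is bounded, and $|T|=|\B^n|/J(t)$. Thus $\rho(E,B_t)^\gamma\lesssim KJ(t)$, and we integrate using \eqref{E:J}.
\end{proof}

\section{Factorization over polynomial graphs}

Let $N=k+l$ and $0<h\le1$. A \emph{cell} is a set of the form
\[
c=h(a+[0,1)^k)\times(b+[0,1)^l),\qquad a\in\Z^k,\ b\in\Z^l.
\]
All cells have the same volume $|c|$, and $c(z)$ denotes the cell containing $z$. Our goal in this section is the following.

\begin{proposition}\label{P:factor}
Let $G\ge0$ be constant on cells, with $\|G\|_2=1$. Suppose that $S=\{G>0\}$ is a finite union of cells contained in $[-3,3]^k\times\R^l$. Then there are ellipsoids $E_z\subseteq C\B^k\times\R^l$, for $z\in S$, which depend only on $c(z)$ and have the following property. For every polynomial map $P:\R^k\to\R^l$ of degree at most $m$,
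\begin{equation}\label{E:factor}
\int_{\{\xi\,:\,(\xi,P(\xi))\in S\}}G(\xi,P(\xi))\,\rho\big(E_{(\xi,P(\xi))},DP(\xi)\big)^{-1/2}\,d\xi\lesssim1 .
\end{equation}
The constants are independent of $h$ and $G$.
\end{proposition}

\subsection{Polynomial hypersurfaces}

By a hypersurface of degree at most $D$ we mean the zero set $Z$ of a nonzero polynomial of degree at most $D$, which we may take to be square-free. Its singular points are null for surface measure and will be ignored, and $\nu$ denotes a unit normal. Given a random hypersurface $Z$ and a cell $c$, define the seminorm
\[
V_c(v)=\frac1{|c|}\,\mathbb E\int_{Z\cap c}|v\cdot\nu|\,d\mathcal H^{N-1}.
\]
It is unchanged if we apply the same invertible linear map to $Z$, $c$ and $v$. After rescaling the cells to unit cubes, Guth's visibility theorem (\cite[Section 6]{Gu10}, see also \cite{CV13}) therefore reads as follows. The randomness comes from Guth's mollification.

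\begin{lemma}[Guth]\label{L:guth}
Let $\mu$ be a finitely supported function from the cells to the nonnegative integers. There is a random hypersurface of degree $\lesssim(\sum_c\mu(c))^{1/N}$ such that, whenever $\mu(c)\ge1$,
\[
\big|\{v=(\xi,y):|(\xi/h,y)|\le1,\ V_c(v)\le1\}\big|\lesssim|c|/\mu(c).
\]
\end{lemma}

The next estimate is a version of Zhang's intersection estimate \cite{Z18}.

\begin{lemma}\label{L:bezout}
Let $Z$ be a random hypersurface of degree $\lesssim D$, and let $S$ be a finite union of cells on which $V_c$ is a norm. Put $U_c=\{v:V_c(v)\le D\}$. Let $\Lambda:\R^j\to\R^N$ be a polynomial immersion of degree at most $m$. Then
\[
\int_{\Lambda^{-1}(S)}\big|\{w\in\R^j:D\Lambda(u)w\in U_{c(\Lambda(u))}\}\big|^{-1}\,du\lesssim1 .
\]
\end{lemma}

\begin{proof}
We first note a fact about a measure $\varsigma$ on $\R^j$ for which $w\mapsto\int|w\cdot v|\,d\varsigma(v)$ is a norm, with unit ball $W$:
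\begin{equation}\label{E:zonoid}
|W|^{-1}\lesssim\int\!\cdots\!\int|\det(v_1,\dots,v_j)|\,d\varsigma(v_1)\cdots d\varsigma(v_j).
\end{equation}
After a linear change of variables, we may assume that $W$ is comparable to $\B^j$. Then $\int\operatorname{dist}(v,L)\,d\varsigma(v)\gtrsim1$ for every proper subspace $L$. Write the determinant as the product of the distances from $v_i$ to the span of $v_1,\dots,v_{i-1}$. Integrating in $v_j,\dots,v_1$ in turn proves \eqref{E:zonoid}.

Let $Z_1,\dots,Z_j$ be independent copies of $Z$. By \eqref{E:zonoid}, the integral in the lemma is at most a constant times
\begin{equation}\label{E:multi}
(D|c|)^{-j}\,\mathbb E\int_{\R^j}\int_{\prod_i(Z_i\cap c(\Lambda(u)))}\big|\det\big(D\Lambda(u)^T\nu(z_i)\big)_{i=1}^j\big|\,dz_1\cdots dz_j\,du,
\end{equation}
where each $dz_i$ is surface measure. The determinant here is the Jacobian of
\[
\Psi:\R^j\times Z_1\times\dots\times Z_j\to\R^{Nj},\qquad\Psi(u,z_1,\dots,z_j)=(z_i-\Lambda(u))_{i=1}^j .
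\]
On the region of integration, $\Psi$ takes values in $(c-c)^j$, a fixed set of volume $\sim|c|^j$. Let $p_i$ be the polynomial defining $Z_i$. A nondegenerate preimage of $(v_1,\dots,v_j)$ corresponds to a nondegenerate solution of the system $p_i(v_i+\Lambda(u))=0$, $1\le i\le j$. There are $\lesssim D^j$ of these by B\'ezout's theorem. The area formula now shows that \eqref{E:multi} is $\lesssim1$.
\end{proof}

\subsection{The proof of Proposition \ref{P:factor}}

\begin{proof}
Choose $Y\ge1$ with $S\subseteq[-3,3]^k\times[-Y,Y]^l$. Let $D$ be an integer which is large in terms of $h$, $Y$ and $G$. Apply Lemma \ref{L:guth} with $\mu(c)=\lceil D^N\int_cG^2\rceil$. Since $\sum_c\mu(c)\le2D^N$, the resulting hypersurface has degree $\lesssim D$.

For each coordinate, add to this hypersurface the hyperplanes that cut the corresponding side of $[-3,3]^k\times[-Y,Y]^l$ into $2D$ equal parts. The degree remains $\lesssim D$, and $V_c$ can only increase. For every cell $c\subseteq S$ we now have
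\[
V_c(\xi,y)\gtrsim D\,(|\xi|+|y|/Y).
\]
For large $D$, this implies $V_c(\xi,y)\ge|(\xi/h,y)|$, so the first constraint in Lemma \ref{L:guth} is redundant. Hence the bodies $U_c$ of Lemma \ref{L:bezout} satisfy $U_c\subseteq C\B^k\times\R^l$ and $|U_c|\lesssim D^N|c|/\mu(c)$. Let $E_z$ be the John ellipsoid of $U_{c(z)}$. Then
\begin{equation}\label{E:size}
G(z)\lesssim|E_z|^{-1/2},\qquad z\in S.
\end{equation}

Fix $P$. For the rest of the proof we abbreviate $E=E_{(\xi,P(\xi))}$, $M=DP(\xi)$ and $A_i=A_i(E,M)$, and we integrate over those $\xi$ with $(\xi,P(\xi))\in S$.

For $I\subseteq\{1,\dots,l\}$, let $\R^I\subseteq\R^l$ be the coordinate subspace, and let $\Pi_I$ be the projection along it onto the complementary one. We apply Lemma \ref{L:bezout} to
\[
\Lambda(\xi,u)=(\xi,P(\xi)+u),\qquad u\in\R^I .
\]
The differential of $\Lambda$ does not depend on $u$. Shearing as in \eqref{E:volume}, we see that the preimage of $E$ under this differential has volume $\sim|E|/|\Pi_I\pi_ME|$. For each $\xi$, the set of $u$ for which $\Lambda(\xi,u)$ lies in the same cell as $\Lambda(\xi,0)$ has measure one. Therefore
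\[
\int\frac{|\Pi_I\pi_ME|}{|E|}\,d\xi\lesssim1,
\]
where a zero-dimensional volume is interpreted as $1$. Any convex body $W\subseteq\R^l$ satisfies $|W+[0,1]^l|=\sum_I|\Pi_IW|$. Thus $|A_2|^{-1}\sim|\pi_ME+\B^l|\sim\sum_I|\Pi_I\pi_ME|$, and summing over $I$ gives
\begin{equation}\label{E:sumI}
\int\frac{d\xi}{|E|\,|A_2|}\lesssim1 .
\end{equation}
Finally, by \eqref{E:size} and \eqref{E:volume},
\[
G\,\rho(E,M)^{-1/2}\lesssim\big(|E||A_1||A_2|\big)^{-1/2}
=\frac1{|E||A_2|}\left(\frac{|E||A_2|}{|A_1|}\right)^{1/2}\lesssim\frac1{|E||A_2|}.
\]
So \eqref{E:factor} follows from \eqref{E:sumI}.
\end{proof}

\section{Restriction to ruled manifolds}

We derive Theorems \ref{T:1} and \ref{T:2} from a single estimate. Let $\Gamma$ be an $n\times l$ matrix of polynomials on $\R^k$ of degree at most $m$, and let $B^\xi(u,\eta)=(u\cdot\nabla\Gamma)(\xi)\eta$. Let $\phi:\R^k\to\R^n$ and $\omega:\R^k\to[0,\infty)$ be measurable, with $\omega$ locally bounded. Define
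\[
\cT f(x,y,t)=\iint e\big(x\cdot\xi+y\cdot\eta+t\cdot[\Gamma(\xi)\eta+\phi(\xi)]\big)\,\omega(\xi)^{1/2}f(\xi,\eta)\,d\xi\,d\eta .
\]

\begin{proposition}\label{P:main}
Let $2<r\le s<\infty$, let $\gamma$ be as in \eqref{E:gamma}, and let $\Omega=\Omega_1\times\Omega_2$ be a product of domains. Then
\[
\|\cT\|^s_{L^2(\Omega)\to L^s_tL^r_{x,y}}\lesssim K:=\sup_{\xi\in\Omega_1,\ \omega(\xi)>0}\omega(\xi)^{s/2}K^\times_\gamma(B^\xi,\Omega).
\]
\end{proposition}

\subsection{The proof of Proposition \ref{P:main}}

\begin{proof}
We may set $\omega=0$ outside $\Omega_1$, and by exhaustion we may assume that $\Omega$ is bounded. Both sides scale in the same way under linear changes of the variables $\xi$ and $\eta$. We may thus assume that $\Omega_1$ and $\Omega_2$ are comparable to, and contained in, unit balls. By density, it suffices to treat smooth $f$ supported in $(-2,2)^{k+l}$.

Let $F(\xi,y)=\int e(y\cdot\eta)f(\xi,\eta)\,d\eta$ and $P_{y,t}(\xi)=y+\Gamma(\xi)^Tt$. Then $DP_{y,t}(\xi)=B^\xi_t$, and
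\[
\cT f(x,y,t)=\int e\big(x\cdot\xi+t\cdot\phi(\xi)\big)\,\omega(\xi)^{1/2}F(\xi,P_{y,t}(\xi))\,d\xi .
\]
Let $G$ be the function which equals $\sup_c|F|$ on each cell $c$. The Hausdorff--Young inequality in $x$ gives
\begin{equation}\label{E:HY}
\|\cT f(\cdot,t)\|_r^r\le\mathcal R G(t):=\int\left(\int\omega(\xi)^{r'/2}G(\xi,P_{y,t}(\xi))^{r'}\,d\xi\right)^{r-1}dy .
\end{equation}
For each $\xi$, the Sobolev embedding on unit cubes and Plancherel's theorem give
\[
\sum_{b\in\Z^l}\sup_{y\in b+[0,1)^l}|F(\xi,y)|^2\lesssim\|f(\xi,\cdot)\|_2^2.
\]
By dominated convergence, we may therefore fix $h$ so small that $\|G\|_2\lesssim\|f\|_2$. It remains to prove the positive estimate
\begin{equation}\label{E:radon}
\int_{\R^n}\mathcal RG(t)^{s/r}\,dt\lesssim K\|G\|_2^s .
\end{equation}

By monotone convergence and homogeneity, we may assume that $G$ is supported on finitely many cells and that $\|G\|_2=1$. Take the ellipsoids $E_z$ from Proposition \ref{P:factor}. For $z=(\xi,y)\in S$, write $\rho_t(z)=\rho(E_z,B^\xi_t)$. On $S$ we have the identity
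\[
\omega^{r'/2}G^{r'}=\big(G\rho_t^{-1/2}\big)^{\frac{r-2}{r-1}}\big(\omega^{r/2}G^2\rho_t^{r/2-1}\big)^{\frac1{r-1}} .
\]
Apply H\"older's inequality to the inner integral in \eqref{E:HY}. The first factor contributes $O(1)$, by \eqref{E:factor} with $P=P_{y,t}$. After the change of variables $y\mapsto y-\Gamma(\xi)^Tt$, we are left with
\[
\mathcal RG(t)\lesssim\int_S\omega(\xi)^{r/2}\rho_t(z)^{r/2-1}\,G(z)^2\,dz .
\]
Now $G^2\,dz$ is a probability measure, $s/r\ge1$, and $\frac sr(\frac r2-1)=\gamma$. Jensen's inequality and Tonelli's theorem give
\[
\int_{\R^n}\mathcal RG(t)^{s/r}\,dt\lesssim\int_S\omega(\xi)^{s/2}\left(\int_{\R^n}\rho(E_z,B^\xi_t)^\gamma\,dt\right)G(z)^2\,dz .
\]
Since $E_z$ does not depend on $t$, Lemma \ref{L:grassmann} bounds the inner integral by a constant times $K^\times_\gamma(B^\xi,\Omega)$. This proves \eqref{E:radon}.
\end{proof}

\subsection{The proofs of Theorems \ref{T:1} and \ref{T:2}}

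\begin{proof}[Proof of Theorem \ref{T:1}]
Take $\Gamma(\xi)\eta=B(\xi,\eta)$, $\phi=0$ and $\omega=1$ in Proposition \ref{P:main}. Together with Lemma \ref{L:knapp}(a), this gives
\begin{equation}\label{E:chain}
K_\gamma(B,\Omega)\lesssim\|\cE_B\|^s_{L^2(\Omega)\to L^s_tL^r_x}\lesssim K^\times_\gamma(B,\Omega)\le K_\gamma(B,\Omega),
\end{equation}
which is \eqref{E:T1}.

For the second assertion, let $\gamma_B$ be the number from Lemma \ref{L:knapp}(c). The condition $q\ge(1+\gamma_B)p'$ is necessary by Lemma \ref{L:knapp}(a). By \eqref{E:T1}, $\cE_B$ maps $L^2(\Omega)$ to $L^{2+2\gamma_B}$. It also maps $L^p(\Omega)$ to $L^\infty$ for every $p\ge1$. Interpolation gives the stated range.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Put $q=2+\frac{4n}d$ and take $r=s=q$, so that $\gamma=\frac{2n}d$. By \eqref{E:chain} and Lemma \ref{L:knapp}(b),
\[
K^\times_\gamma(B^\xi,\R^d)\sim\cA(B^\xi)^{-n}.
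\]
The density $\omega$ of $\sigma$ is upper semicontinuous and satisfies $\omega(\xi)^{q/2}=\cA(B^\xi)^n$. So \eqref{E:T2} is Proposition \ref{P:main} applied to $\omega^{1/2}f$.

Conversely, suppose that the estimate holds with a continuous weight $\omega$. Fix $\xi_0$ and a pair $(A_1\times A_2,T)$ which is flat for $B^{\xi_0}$. Since $k=l$, the set $(\xi_0+\lambda A_1)\times\lambda^{-1}A_2$ has volume $|A_1||A_2|$ for every $\lambda>0$. On this set, uniformly for $t\in T$,
\[
t\cdot[\Gamma(\xi)\eta+\phi(\xi)]=t\cdot[\Gamma(\xi_0)\eta+\phi(\xi_0)]+t\cdot B^{\xi_0}(\xi-\xi_0,\eta)+o(1)
\]
as $\lambda\to0$. The first term on the right is affine in $\eta$, so it only translates and modulates the extension. The computation in Lemma \ref{L:knapp}(a) therefore bounds $\omega(\xi_0)^{q/2}(|A_1||A_2|)^\gamma|T|$ by a constant independent of $\xi_0$ and of the pair. Taking the supremum over pairs bounds $\omega(\xi_0)^{q/2}$ by a constant multiple of $\cA(B^{\xi_0})^n$.

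Finally, if $Q$ vanishes on a subspace of dimension $d/2$, then in suitable coordinates $Q(\xi,\eta)=B(\xi,\eta)+\phi(\xi)$, with $B$ bilinear and $\phi$ quadratic. Letting $\lambda\to0$ in $Q(\lambda\xi,\lambda^{-1}\eta)$ shows that $\cA(Q)\le\cA(B)$. Hence \eqref{E:T2} applies when $Q$ is well-curved. The converse is Lemma \ref{L:knapp}(a) and (b).
\end{proof}

\section{General quadratic manifolds}

Given $Q$, define the bilinear map $B:\R^d\times\R^d\to\R^n$ by
\[
B(\xi,\eta)=Q(\eta+\xi/2)-Q(\eta-\xi/2),\qquad\text{so that}\qquad B_t=Q_t .
\]
Because $Q_t$ is symmetric, polarization does not create any new Knapp examples.

\begin{lemma}\label{L:symm}
For every domain $\Omega$ and every $\gamma>0$, $K^\times_{\gamma/2}(B,\Omega\times\Omega)\lesssim K_\gamma(Q,\Omega)$.
\end{lemma}

\begin{proof}
Let $A_1,A_2\subseteq\Omega$ be ellipsoids such that $(A_1\times A_2,T)$ is flat for $B$. Simultaneous diagonalization provides a basis $v_1,\dots,v_d$ and numbers $\lambda_i>0$ with
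\[
A_1=\Big\{\sum a_iv_i:|a|\le1\Big\},\qquad A_2=\Big\{\sum a_i\lambda_iv_i:|a|\le1\Big\}.
\]
For $t\in T$, flatness and symmetry give
\[
|\langle Q_tv_i,v_j\rangle|\le\min\{\lambda_i^{-1},\lambda_j^{-1}\}\le(\lambda_i\lambda_j)^{-1/2}.
\]
Let $A$ be the convex hull of the points $\pm\lambda_i^{1/2}v_i$. Each of these points lies in $A_1\cup A_2$, so $A\subseteq\Omega$. The last display shows that $(A,T)$ is flat for $Q$, and $|A|^2\sim|A_1||A_2|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
The lower bound is Lemma \ref{L:knapp}(a). For the upper bound, let $f\in L^2(\Omega)$ have compact support, and set
\[
g(\xi,\eta)=f(\eta+\xi/2)\,\overline{f(\eta-\xi/2)} .
\]
Then $g$ is supported in $2\Omega\times\Omega$ and $\|g\|_2=\|f\|_2^2$. A change of variables gives
\[
\cE_Bg(x,y,t)=\cE_Qf(x+y/2,t)\,\overline{\cE_Qf(x-y/2,t)},
\]
so $\|\cE_Bg(\cdot,t)\|_r=\|\cE_Qf(\cdot,t)\|_r^2$. Since $s/2\ge r$, we may apply \eqref{E:chain} with $s/2$ in place of $s$. With Lemma \ref{L:symm}, this yields
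\[
\|\cE_Qf\|^s_{L^s_tL^r_x}=\|\cE_Bg\|^{s/2}_{L^{s/2}_tL^r_{x,y}}
\lesssim K^\times_{\gamma/2}(B,2\Omega\times\Omega)\|f\|_2^s\lesssim K_\gamma(Q,\Omega)\|f\|_2^s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:4}]
The relation $\frac{2n}s+\frac dr=\frac d2$ says that $\gamma=\frac{2n}d$, and then $s\ge2r$ is equivalent to $r\le2+\frac{2n}d$. Thus (i) implies (iii), by Theorem \ref{T:3} and Lemma \ref{L:knapp}(b). Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{L:knapp}(a) and (b).

For the last assertion, we may take $\Omega=\B^d$. Put $\gamma=\frac{q_0}2-1$. In view of the $L^2\to L^\infty$ bound, it suffices to treat $q=q_0+2$ and $q=2q_0-2$.

For $q=q_0+2$, apply Theorem \ref{T:3} with $r=2+\gamma$ and $s=2r=q$. Then use Bernstein's inequality to pass from $L^r_x$ to $L^q_x$.

Now let $q=2q_0-2=2+4\gamma$, and write $\Delta(t)=\det(I+Q_t^2)$. For $E=\B^{2d}$, both $A_1(E,Q_t)$ and $A_2(E,Q_t)$ have volume $\sim\Delta(t)^{-1/2}$. Lemmas \ref{L:grassmann} and \ref{L:symm} therefore give
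\begin{equation}\label{E:Delta}
\int_{\R^n}\Delta(t)^{-\gamma/2}\,dt\lesssim K_\gamma(Q,\B^d)<\infty .
\end{equation}
The Fourier multiplier $e^{-\pi|\zeta|^2}e(t\cdot Q(\zeta))$ is bounded by $1$, and its kernel is bounded by $\Delta(t)^{-1/4}$. Its norm from $L^{q'}$ to $L^q$ is thus at most $\Delta(t)^{-(q-2)/(4q)}$. By \eqref{E:Delta}, this function of $t$ belongs to $L^{q/2}(\R^n)$. Young's inequality in $t$ and the $TT^*$ argument show that $f\mapsto\cE_Q(e^{-\pi|\zeta|^2/2}f)$ maps $L^2(\R^d)$ to $L^q$, which completes the proof.
\end{proof}

\end{document}
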